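\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\Ham}{\mathrm{Ham}_{\mathrm{c}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}

\begin{document}

\title[Aperiodic limits of Reeb flows]{Aperiodic limits of Reeb flows
and the Weinstein conjecture for confoliations}
\author{Claude}
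\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Weinstein conjecture fails as soon as the contact form
is allowed to degenerate, and that it fails near every contact structure
in dimension at least five. The symplectisation of any closed contact
manifold of such a dimension contains a smooth hypersurface without
closed characteristics that is the graph of a continuous function.
The induced $1$-form defines a confoliation and is a smooth limit of
contact forms. In particular, for $n\geq 3$ there is a smooth compact
hypersurface in $\R^{2n}$ that meets every ray from the origin exactly
once and has no closed characteristic. In the first part we construct
Hamiltonian plugs that are graphs and have discontinuous holonomy.
In the second part we use open books and symplectic caps to show that
such plugs can remove all periodic orbits.
\end{abstract}

\maketitle

\section{Introduction}
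In 1978, Rabinowitz~\cite{rabi78} proved that a compact hypersurface
in the standard symplectic $\R^{2n}$ carries a closed characteristic
if it is transverse to the rays from the origin.
Weinstein~\cite{wein79} recognised this transversality as a contact
condition. In its present form, his conjecture asserts that every Reeb
flow on a closed contact manifold has a periodic orbit. It has been
confirmed for hypersurfaces of contact type in $\R^{2n}$ by
Viterbo~\cite{vite87}, and in dimension three by Taubes~\cite{taub07}.

Some hypothesis of this kind is needed. Starting from a hypersurface
with finitely many closed characteristics, Ginzburg and Herman
destroyed all of them with Hamiltonian versions of Wilson's
plug~\cite{wils66}; see \cite{ginz97} and the survey~\cite{ginz00}.
Other such plugs were found by Kerman~\cite{kerm02} and by Geiges,
R\"ottgen and Zehmisch~\cite{grz16}. A smooth example in $\R^4$ is the
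subject of the recent preprint~\cite{seif26}.

On the border between these two regimes lie the hypersurfaces of
\emph{confoliation type}. Here the symplectic form has a primitive
$\beta$ on the hypersurface, of dimension $2m+1$ say, with
$\beta\wedge(\rmd\beta)^m\geq 0$ in place of the strict inequality.
Cieliebak~\cite[Corollary~J]{ciel97}, cf.~\cite[Section~3]{agz18},
produced such hypersurfaces with any finite number $k\geq 2$ of closed
characteristics. To our knowledge it has remained open whether
a hypersurface of confoliation type needs to have a closed
characteristic at all. A special case is the question whether
Rabinowitz's theorem extends to the smooth boundary of a domain that is
star-shaped in the elementary sense, with tangent rays allowed.

In this paper we answer both questions in the negative in
dimension $2m+1\geq 5$, and we do so for every contact manifold.
We prove that the symplectisation of any closed contact manifold
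$(M,\xi)$ of dimension at least five contains a smooth hypersurface
without closed characteristics that meets every Liouville flow line
exactly once. It is transverse to these lines outside a set of
codimension two, and it is a $C^{\infty}$-limit of hypersurfaces that
are everywhere transverse. The precise statement is
Theorem~\ref{thm:main}. Thus, whatever the topology of $M$ and $\xi$,
existence of periodic orbits is lost in a smooth limit of
contact forms.

The proof has two parts. In Section~\ref{section:plugs} we construct
plugs that are graphs over a Reeb flow box. The orbits they trap
converge to irrational tori on which the Liouville form vanishes in the
flow direction. This suffices for the irrational ellipsoid, and hence
for the statement about~$\R^{2n}$. A general Reeb flow, however,
may have a dense set of periodic orbits, whereas our plugs only trap
sets of codimension one. We therefore break the mirror symmetry of the
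plug so that its holonomy jumps along a hypersurface.
Commutators of such jumps permute arbitrary congruent pieces of a
cross-section (Theorem~\ref{thm:plugs}). In effect, this allows us to
cut the flow and reconnect it.

In Section~\ref{section:aperiodic} we show that cutting and
reconnecting is enough. We assign to the characteristic flow on a closed
manifold a class in an abelian group, which records its return map up
to such operations. This class vanishes on the boundary of a compact
symplectic manifold, and hence for every Reeb flow, since contact
manifolds have symplectic caps. In an open book we can then trade the
unknown monodromy for the flow near the binding. The latter is chosen
to have periodic orbits in the binding only, and these can be trapped.

Apart from standard symplectic topology, the proof relies on two
published theorems: Giroux's existence theorem for open books, and the
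existence of symplectic caps due to Conway--Etnyre and Lazarev.
Both are stated where they are needed. We make no claim about
dimension three, or about the Weinstein conjecture for
genuine contact forms.

\section{Plugs with discontinuous holonomy}
\label{section:plugs}
Throughout, $m\geq 2$, and contact structures are cooriented.
Hamiltonian vector fields are defined by $\omega(X_H,\,.\,)=-\rmd H$,
and $\Ham$ denotes the group of diffeomorphisms generated by compactly
supported Hamiltonians.

The symplectisation of $(M,\alpha)$ is $\R^+\times M$ with
Liouville form $s\alpha$ and Liouville vector field $Y=s\partial_s$.
By a \emph{Liouville graph} we mean a smooth hypersurface in
$\R^+\times M$ that is the graph of a continuous function
$M\rightarrow\R^+$. We call it \emph{almost transverse} if the
Liouville form restricts to a nowhere zero $1$-form on it, and $Y$ is
transverse to it outside a compact subset of a finite union of
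submanifolds of codimension two. These notions only depend on
$\ker\alpha$.

Let $(F,\lambda)$ be an exact symplectic manifold of dimension~$2m$,
and equip $\R\times F$ with the contact form $\rmd t+\lambda$.
A \emph{plug over} $F$ is an almost transverse Liouville graph over
$\R\times F$ that has no closed characteristics and equals $\{s=1\}$
outside a compact subset of $\R\times F$, its \emph{support}.
For $x\in F$, follow the characteristic that arrives from $t=-\infty$
along $\R\times\{x\}$. Either it leaves for $t=+\infty$ along some line
$\R\times\{x'\}$, or we say that $x$ is \emph{trapped}. The partially
defined map $x\mapsto x'$ is the \emph{holonomy} of the plug.

Plugs can be shifted in the $t$-direction and stacked on top of each
other, which composes their holonomies. If $j\co F\rightarrow F'$ is an
embedding with $j^*\lambda'=\lambda-\rmd g$, then
$(t,x)\mapsto(t+g(x),j(x))$ preserves the contact forms and transports
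plugs over $F$ to plugs over~$F'$. If $F$ is a hypersurface in
$(M,\alpha)$ transverse to the Reeb flow and $\lambda=\alpha|_{TF}$,
then $\alpha=\rmd t+\lambda$ in the coordinates given by that flow. So a
plug can be inserted into any flow box that contains its support.

Next we describe the holonomies we want to realise. A set is
\emph{thin} if it is contained in a finite union of compact subsets of
smooth hypersurfaces. A \emph{tile} is a relatively compact subset
of a symplectic $2m$-manifold that, near any point of the manifold,
is a finite Boolean combination of half-spaces $\{v>0\}$, where $v$
is smooth and $\rmd v\neq 0$. An injective map defined on a tile is
\emph{piecewise symplectic} if the tile can be partitioned into finitely
many tiles, on each of which the map extends to a symplectic embedding
of a neighbourhood of the closure. Such maps can be composed and inverted,
and they preserve tiles and thin sets.

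Let $(W,\lambda)$ be a connected Liouville domain of dimension $2m$ with
boundary~$B$, and $\hW=W\cup\bigl([1,\infty)\times B\bigr)$ its
completion, with $\lambda=\rho\alpha_B$ on the cylindrical end.
For any non-empty open set $O\subset B$ and any $\rho_0>1$, the set
$(\rho_0,\infty)\times O$ contains any number of disjoint Darboux balls
of any size, since we can expand small ones by the Liouville flow.
Hence \emph{every tile admits a piecewise symplectic embedding
into $(\rho_0,\infty)\times O$}.

We write $\Pi$ for the group of bijections of $\hW$ that are piecewise
symplectic on some tile and the identity outside it.
Given a tile $P$ and piecewise symplectic embeddings
$j_1,\ldots,j_k\co P\rightarrow\hW$ with disjoint images, any
permutation $\pi$ of $\{1,\ldots,k\}$ defines an element
$\pi_P\in\Pi$ that sends $j_i(x)$ to $j_{\pi(i)}(x)$ and fixes all
other points. We call $\pi_P$ a \emph{swap} if $\pi$ is a transposition,
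and a \emph{$3$-cycle} if $\pi$ is one. The swaps and the $3$-cycles
generate normal subgroups $\Sym$ and $\Alt$ of~$\Pi$, respectively.
A plug \emph{realises} $g\in\Pi$ if, outside some thin set, its holonomy
is defined and equal to~$g$.

\begin{thm}
\label{thm:plugs}
(a) For any thin set $E\subset F$ and any $\delta>0$ there is a plug
with support in $(0,\delta)\times F$ that traps all points of $E$, and
whose holonomy is the identity wherever it is defined.

(b) Every element of the group generated by $\Alt$ and $\Ham(\hW)$ is
realised by a plug over~$\hW$.
\end{thm}

\begin{rem}
Reeb orbits can be trapped by an irrational torus, as shown
in~\cite{grz14}. But a plug as in (a) can never be everywhere transverse
to~$Y$, for it would turn an irrational ellipsoid into a counterexample
to Rabinowitz's theorem. The mirror symmetry in our model is Wilson's,
and irrational tori serve as trapped sets in~\cite{kerm02,grz16}.
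Plugs whose holonomy jumps across the trapped set go back to the twisted
plug of G.~Kuperberg~\cite{kupe96} in dimension three. The groups $\Sym$
and $\Alt$ are modelled on the symmetric and alternating full groups of
Nekrashevych~\cite{nekr19}.
\end{rem}

We shall use two elementary facts. First, any two germs of cooriented
hypersurfaces in symplectic $2m$-manifolds are symplectomorphic.
Secondly, in a connected symplectic manifold, finitely many germs of
symplectomorphisms, with distinct sources and distinct targets, are the
germs of a single element of~$\Ham$.

\subsection{Plugs from Hamiltonian functions}
Let $F$ be either $\hW$ or $\C^m$ with its radial Liouville form.
Write $Z$ for the Liouville vector field of~$F$, and $Z^{\tau}$ for its
flow. In the coordinates $(s,t,w)$ with $w=Z^{\log s}(x)$, the Liouville
form of the symplectisation of $\R\times F$ becomes $s\,\rmd t+\lambda$,
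and $Y=s\partial_s+Z$. For a continuous, compactly supported function
$h\co\R\times F\rightarrow\R$ and $\varepsilon>0$ we set
\[ \Sigma_h:=\{s=1-\varepsilon h(\varepsilon t,w)\}.\]

\begin{lem}
\label{lem:graph}
Suppose that the graph of $h$ is a smooth hypersurface, and that $h$ is
smooth along the flow lines of $Z$, with $Zh$ bounded. Then $\Sigma_h$
is a Liouville graph for $\varepsilon$ small. Wherever $h$ is smooth,
$\Sigma_h$ is transverse to~$Y$, and its characteristics are directed by
$\partial_t+\varepsilon X_{h(\varepsilon t,\,.\,)}$.
\end{lem}

\begin{proof}
Along a flow line of $Y$, the function
$s-1+\varepsilon h(\varepsilon t,w)$ has derivative $s+\varepsilon Zh$.
For $\varepsilon$ small, the function is negative on $\{s\leq 1/2\}$ and
positive on $\{s\geq 2\}$, and its derivative is positive on
$\{s\geq 1/2\}$. So it has a unique zero, which depends continuously on
the flow line. Where $h$ is smooth, the symplectic form restricts to
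$\rmd\lambda-\varepsilon\,\rmd_wh\wedge\rmd t$, whose kernel is as
stated.
\end{proof}

For smooth $h$ we obtain a plug whose holonomy is the diffeomorphism
generated by the time-dependent Hamiltonian~$h$. So all elements of
$\Ham(\hW)$ are realised by plugs.

\subsection{The model plug}
On $\C^m$ we use the actions $I_j=|z_j|^2/2$ and the angles $\theta_j$,
so that $\lambda=\sum I_j\,\rmd\theta_j$. `Invariant' will mean
invariant under the standard torus action. Set
\[ u:=I_1-\sqrt{2}\,I_2.\]
Then $Zu=u$, and $X_u=\partial_{\theta_1}-\sqrt{2}\,\partial_{\theta_2}$
has no periodic orbits where $I_1I_2>0$. Fix a point $z_0$ of the cone
$\{u=0\}$ with all $I_j(z_0)>0$. Let $N=\{|I-I(z_0)|\leq r_0\}$, with
$r_0>0$ so small that all $I_j$ are positive on~$N$.

For a smooth invariant function $\chi$ with support in $N$, let
$A_{\chi}$ be the bijection of $\C^m$ that equals the time-one map of
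$\chi u$ on $\{u>0\}$, and the identity on $\{u\leq 0\}$.
Notice that $A_{\chi}^{-1}=A_{-\chi}$.

\begin{prop}
\label{prop:model}
There is a plug over $\C^m$ that traps the points of $N\cap\{u=0\}$ and
has holonomy $A_{\chi}$ at all other points.
\end{prop}

\begin{proof}
Choose a smooth invariant function $\psi$ with zero set~$N$. Define
$e(t,w)$ as the unique real solution of
\begin{equation}
\label{eqn:cubic}
e\,(e^2+t^2+\psi^2)=u.
\end{equation}
This function is continuous, and it is smooth outside
$\Delta:=\{0\}\times(N\cap\{u=0\})$. Its graph is a smooth hypersurface
over $\Delta$ as well, with tangent space $\ker\rmd u$. Indeed, at these
points the differential of the left-hand side of~\eqref{eqn:cubic}, read
as a function of $(t,w,e)$, vanishes, while $\rmd u\neq 0$.

Let $\kappa(t,w)$ be a smooth invariant function with compact support in
$\{|t|<1\}$ and equal to $1$ near~$\Delta$. Set $e_1:=\kappa e$.
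In Appendix~\ref{appendix} we check the following.
\begin{itemize}
\item[(i)] The function $e_1$ is smooth along the flow lines of $Z$, and
$Ze_1$ is bounded.
\item[(ii)] There are a constant $c_0>0$ and a smooth invariant function
$q$ on $\C^m$ such that $\int_{\R}e_1^2\,\rmd t=c_0|u|-q$ on~$N$.
\end{itemize}
Put $\chi_1:=\chi/(2c_0)$, and choose a smooth invariant function $h_0$
with compact support in $\{|t|<1\}$ and
$\int_{\R}h_0\,\rmd t=\chi_1q+\chi u/2$. Now define
\[ h(t,w):=e_1(t+2,w)+\chi_1(w)\,e_1(t+2,w)^2+h_0(t,w)-e_1(t-2,w).\]
By (ii) we have
\begin{equation}
\label{eqn:mean}
\int_{\R}h\,\rmd t=\frac{\chi}{2}\,(|u|+u)=\chi\cdot\max(u,0).
\end{equation}

The function $h$ is smooth outside the two translates of $\Delta$ at
$t=\pm 2$. Near these, its graph is obtained from that of $e$ by a shift
in $t$ and one of the maps $e\mapsto e+\chi_1e^2$ or $e\mapsto -e$.
Both are local diffeomorphisms near $e=0$. So the graph of $h$ is smooth,
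and by (i) Lemma~\ref{lem:graph} applies.

Let $\Delta_{\pm}\subset\Sigma_h$ be the two copies of~$\Delta$. They are
compact subsets of submanifolds of codimension two. Along them the
tangent space of $\Sigma_h$ is $\ker\rmd u$. This contains $\partial_t$,
on which the Liouville form is non-zero. So $\Sigma_h$ is almost
transverse. The characteristic direction along $\Delta_{\pm}$ is $X_u$.
Hence $\Delta_{\pm}$ are unions of characteristics, none of them closed.
On all other characteristics $t$ is strictly monotone and $I$ is
constant, by Lemma~\ref{lem:graph}. Thus $\Sigma_h$ is a plug.

A characteristic entering at a point of $N\cap\{u=0\}$ cannot reach the
level $t=-2/\varepsilon$, since it would have to meet~$\Delta_-$.
So it is trapped. A characteristic entering at any other point stays
on a torus near which $h$ is smooth for all~$t$, and it traverses the
plug. Invariant functions Poisson commute, so the holonomy is the
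time-one map of~\eqref{eqn:mean}.
\end{proof}

\subsection{A $3$-cycle as a commutator}
\label{subsection:commutator}
We fix $\chi$ equal to $1$ near the torus through~$z_0$, and we identify
a large ball in $\C^m$ with a Darboux ball in~$\hW$. Then
$A:=A_{\chi}$ becomes an element of~$\Pi$, and both $A$ and $A^{-1}$ are
realised by plugs. By stacking, so is every element of the group
\[ \calG:=\langle\Ham(\hW),A\rangle\subset\Pi.\]
Write $R$ for the time-one map of $u$ on~$\C^m$.

\begin{lem}
\label{lem:cycle}
Every sufficiently small open ball $D$ around $z_0$ contains a tile $S$,
with closure in~$D$, such that $S$ coincides with $\{u>0\}$ near~$z_0$,
and the $3$-cycles defined by the embeddings $\id,R,R^{-1}$ of $S$ lie
in~$\calG$.
\end{lem}

\begin{proof}
Take $D$ inside $\{\chi=1\}$, with $D$, $R(D)$ and $R^{-1}(D)$ pairwise
disjoint. Let $A'\in\calG$ be the composition of $A$ with the time-one
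map of $-\chi u$. It is the identity on $\{u>0\}$ and equals $R^{-1}$ on
$D\cap\{u\leq 0\}$. Choose $k\in\Ham(D)$ with $u(k^{-1}(z_0))<0$, and set
$A'':=kA'k^{-1}$.

The maps $A$ and $A''$ are the identity outside $U:=\{u>0\}$ and
$U'':=k(\{u\leq 0\})$, respectively. The intersection $S:=U\cap U''$
lies in the support of~$k$, and it coincides with $U$ near~$z_0$.
On $S$ we have $A=R$ and $A''=R^{-1}k^{-1}$. In particular, $A(S)$ is
disjoint from~$U''$.

Let $\sigma$ be the swap of $S$ and $A(S)$ given by~$A$. Then $A=\sigma$
on $U''$, whence $AA''A^{-1}=\sigma A''\sigma$ and
\[ AA''A^{-1}(A'')^{-1}=\sigma\cdot A''\sigma (A'')^{-1}.\]
The second factor swaps $A''(S)$ and $A(S)$. So the product is a $3$-cycle
for the embeddings $\id,R,R^{-1}k^{-1}$ of~$S$. Conjugation by
$R^{-1}kR\in\Ham(R^{-1}(D))$ replaces the third embedding by $R^{-1}$
and leaves the other two unchanged.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plugs}}
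(a) By stacking plugs in disjoint subintervals of $(0,\delta)$, we may
assume that $E$ is a compact subset of the hyperplane $\{y_m=0\}$ in a
Darboux ball of~$F$.

Take the plug of Proposition~\ref{prop:model} with $\chi=0$. Transport it
by an element of $\Ham(\C^m)$ that maps the germ of $\{u=0\}$ at $z_0$ to
the germ of $\{y_m=0\}$ at~$0$. For some $C,r>0$, the new plug has
support in $\{|t|\leq C,\,|z|\leq C\}$ and traps $\{y_m=0,\,|z|\leq r\}$.
Rescale it by $(t,z)\mapsto(\nu^2t,\nu z)$ with $\nu>0$ small. Then move
it to a point $p\in E$ by the lift
\[ (t,z)\longmapsto(t+g_p(z),p+z),\;\;\; g_p(0)=0,\]
of the translation. The functions $g_p$ are uniformly Lipschitz for
$p\in E$. So the result has support in $\{|t|\leq C'\nu\}\times
\{|z-p|\leq C\nu\}$, with $C'$ independent of $p$ and~$\nu$. It traps the
$r\nu$-neighbourhood of $p$ in the hyperplane.

Let $p$ range over a maximal $r\nu$-separated subset of~$E$, so that
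these neighbourhoods cover~$E$. Each ball $\{|z-p|\leq C\nu\}$ meets at
most $n_0$ others, with $n_0$ independent of~$\nu$. Hence the plugs can be
divided into $n_0+1$ families, each with pairwise disjoint supports.
Stacking these families takes a $t$-interval of length $O(\nu)$, which
is less than $\delta$ for $\nu$ small.

(b) It suffices to show that every $3$-cycle lies in~$\calG$. Consider
first an open Darboux ball $V$ and symplectic embeddings
$j_1,\ldots,j_5\co V\rightarrow\hW$ with disjoint images. Let $\calR$ be
the collection of tiles $P$ in $V$ such that $\pi_P\in\calG$ for all
even permutations $\pi$ of five letters. We claim that $\calR$ contains
all tiles in~$V$.

We have $[\pi_P,\pi'_Q]=[\pi,\pi']_{P\cap Q}$. Since the alternating
group on five letters is perfect, $\calR$ is closed under intersections.
It is then also closed under differences and unions. Moreover, $\calR$ is
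invariant under $\Ham(V)$, as one sees by letting this group act on the
five copies of $V$ simultaneously.

Let $p\in V$, and let $\{v>0\}$ be a half-space with $v(p)=0$. Choose a
symplectic germ $g\co(V,p)\rightarrow(\C^m,z_0)$ that maps it to
$\{u>0\}$. For any three distinct indices $a,b,c$ there is an element
of $\Ham(\hW)$ that carries the germs $g,Rg,R^{-1}g$ to the germs of
$j_a,j_b,j_c$ at~$p$. Apply Lemma~\ref{lem:cycle} with $D$ so small that
these finitely many identities hold on $g^{-1}(D)$. We obtain an
arbitrarily small tile $g^{-1}(S)\in\calR$ that coincides with $\{v>0\}$
near~$p$. By moving an interior point of this tile to $p$ with a
Hamiltonian diffeomorphism of small support, we see that $\calR$ also
contains arbitrarily small neighbourhoods of~$p$.

It follows that for any tile $P$ in $V$, every point has a neighbourhood
whose intersection with $P$ lies in~$\calR$. By compactness,
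$P\in\calR$. This proves the claim.

Now take any $3$-cycle, given by $j_1,j_2,j_3\co P\rightarrow\hW$. After
subdividing $P$ we may assume that the $j_i$ extend to symplectic
embeddings of a Darboux ball $V$ containing the closure of~$P$. Choose
further embeddings $j_4,\ldots,j_7$ of~$V$, with images disjoint from
each other and from those of $j_1,j_2,j_3$. For $i=1,2,3$, the claim
applied to $j_i,j_4,\ldots,j_7$ gives $(i\,4\,5)_P\in\calG$. The three
permutations $(i\,4\,5)$ generate the alternating group on
$\{1,\ldots,5\}$, so $(1\,2\,3)_P\in\calG$. This completes the proof of
Theorem~\ref{thm:plugs}.

\section{Liouville graphs without closed characteristics}
\label{section:aperiodic}
Inserting the plugs of Theorem~\ref{thm:plugs}(a) into an irrational
ellipsoid already gives a Liouville graph without closed characteristics
over the standard sphere. We now obtain such a graph over an arbitrary
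contact manifold.

\begin{thm}
\label{thm:main}
Let $(M,\xi)$ be a closed, connected contact manifold of dimension
$2m+1\geq 5$.

(a) The symplectisation of $(M,\xi)$ contains an almost transverse
Liouville graph without closed characteristics.

(b) There is a smooth family of $1$-forms $\beta_{\nu}$, $\nu\in[0,1]$,
on $M$ with the following properties:
\begin{itemize}
\item[(i)] For $\nu>0$, the form $\beta_{\nu}$ is a contact form whose
kernel is isotopic to~$\xi$.
\item[(ii)] The form $\beta_0$ is nowhere zero, it satisfies
$\beta_0\wedge(\rmd\beta_0)^m\geq 0$, and $\rmd\beta_0$ has rank $2m$
everywhere.
\item[(iii)] The line field $\ker\rmd\beta_0$ has no closed orbit.
\end{itemize}
\end{thm}

The symplectisation of the standard sphere is $\R^{2n}\setminus\{0\}$,
and that of a unit cotangent bundle is the complement of the zero
section. This gives the following special cases.

\begin{cor}
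\label{cor:star}
For $n\geq 3$ there is a smooth compact hypersurface in $\R^{2n}$ that
meets every ray from the origin exactly once and has no closed
characteristic. For every closed, connected manifold $Q$ of dimension at
least three there is a smooth compact hypersurface in $T^*Q$ that meets
every fibrewise ray exactly once and has no closed characteristic.
\end{cor}

\begin{rem}
(1) By the Arzel\`a--Ascoli theorem, the infimum of the Riemannian
lengths of the periodic Reeb orbits of $\beta_{\nu}$ tends to infinity as
$\nu\rightarrow 0$. So this length cannot be bounded in terms of
upper bounds for the derivatives of a contact form $\beta$ and a lower
bound for $|(\rmd\beta)^m|$, for any contact structure in these
dimensions.

(2) The dilates of the hypersurface in $\R^{2n}$ are pairwise disjoint
and fill $\R^{2n}\setminus\{0\}$, yet none of them has a closed
characteristic. Thus, in the almost existence theorem of Hofer, Zehnder
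and Struwe~\cite{hoze94}, it is not enough for the levels of the
Hamiltonian to be smooth while the Hamiltonian itself is only continuous.
\end{rem}

\subsection{The class of a piecewise symplectic bijection}
Any element of $\Pi$ can be conjugated by a swap so that its support
misses a given compact set. Hence $\Pi/\Sym$ is abelian. It follows that
\[ \calN:=\Sym\cdot\Ham(\hW)\]
is a normal subgroup of~$\Pi$, and $K:=\Pi/\calN$ is an abelian group,
which we write additively.

Let $T$ be a piecewise symplectic bijection of any tile~$\Omega$. Embed
$\Omega$ piecewise symplectically into $\hW$ and extend $T$ by the
identity. This defines a class $[T]\in K$. Two embeddings with disjoint
images give elements that are conjugate by a swap, and any two embeddings
can be compared with a third, disjoint one. So $[T]$ is well defined. It
is the analogue of the index in Matui's theory of topological full
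groups~\cite{matu12}.

The class is additive under composition and disjoint union. It vanishes
for compactly supported Hamiltonian diffeomorphisms of any symplectic
$2m$-manifold, since by Banyaga's fragmentation lemma~\cite{bany78} these
are products of Hamiltonian diffeomorphisms supported in Darboux balls.

\begin{lem}
\label{lem:induced}
Let $\Omega'\subset\Omega$ be a tile that meets every orbit segment
of $T$ of some fixed length, and let $T'$ be the first return map
to~$\Omega'$. Then $[T']=[T]$.
\end{lem}

\begin{proof}
Let $P_k\subset\Omega'$ be the tile of points with return time~$k$. The
finitely many tiles $T^i(P_k)$, $0\leq i<k$, partition~$\Omega$. Let $C$
be equal to $T$ on $T^i(P_k)$ for $i<k-1$, and to $T^{1-k}$ on
$T^{k-1}(P_k)$. Then $C$ is a product of swaps, and $T=T'C$, where $T'$
is extended by the identity.
\end{proof}

The difference between $\Sym$ and $\Alt$ is accounted for by a single
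swap.

\begin{lem}
\label{lem:parity}
For each $g\in\Sym$ there is a tile $P$ such that $\sigma g\in\Alt$ for
every swap $\sigma$ of two copies of~$P$.
\end{lem}

\begin{proof}
Two swaps of copies of the same tile are congruent modulo~$\Alt$. If the
four copies are disjoint, this holds because $(1\,2)(3\,4)$ is a product
of $3$-cycles; in general, compare both with a third swap far away.
Write $g$ as a product of swaps of copies of tiles $P_1,\ldots,P_k$.
Modulo $\Alt$ we may assume that all these copies are disjoint. Then
$g$ is a swap of two copies of $P:=P_1\sqcup\ldots\sqcup P_k$.
\end{proof}

\subsection{The class of a characteristic flow}
By an \emph{odd-symplectic manifold} we mean a closed manifold $\Sigma$
of dimension $2m+1$, with a closed $2$-form $\omega$ of rank $2m$ and
an orientation of $\ker\omega$. A \emph{complete transversal} is a compact
hypersurface $\Omega\subset\Sigma$ with boundary, transverse to the
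characteristics, whose interior meets each of them. It is a tile in a
slightly larger transversal. By compactness, every characteristic meets
$\Omega$ within bounded time in either direction.

Complete transversals exist inside any open set that meets every
characteristic. To find one, take finitely many small transverse discs,
and make them disjoint by covering them with smaller discs and pushing
those slightly along the flow.

The first return map $T\co\Omega\rightarrow\Omega$ is a piecewise
symplectic bijection. Indeed, near a given point there are finitely many
symplectic holonomy germs $\gamma_1,\gamma_2,\ldots$ into the larger
transversal, ordered by time, such that $T(x)=\gamma_i(x)$ for the first
$i$ with $\gamma_i(x)\in\Omega$. We set
\[ [\Sigma]:=[T]\in K.\]
Given two complete transversals $\Omega_1,\Omega_2$, choose a third one
$\Omega_3$ disjoint from both. Lemma~\ref{lem:induced}, applied to
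$\Omega_i\sqcup\Omega_3$, shows that $[\Sigma]$ does not depend on the
transversal. Reversing the orientation of the characteristics changes
the sign of the class.

\begin{lem}
\label{lem:deform}
The class $[\Sigma]$ is constant along any smooth family of
odd-symplectic forms $\omega+\rmd\eta_{\nu}$. In particular, isotopic
hypersurfaces in a symplectic manifold have the same class.
\end{lem}

\begin{proof}
It is enough to compare $\omega$ and $\omega+\rmd\eta$ for $\eta$ small.
Cover $\Sigma$ by finitely many open sets, each relatively compact in the
interior of a flow box $[0,1]\times D$ of~$\omega$, with $D$ a disc.
By a partition of unity, we need only compare two forms close to $\omega$
that differ by the differential of a small $1$-form supported in one such
open set.

Choose a complete transversal for $\omega$ that meets the flow box
precisely in $\{0\}\times D$. It is also complete for the two nearby
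forms, and they induce the same symplectic form on it. Their return maps
differ by composition with a compactly supported symplectomorphism of the
open disc. Linear interpolation between the two forms gives a compactly
supported symplectic isotopy from this map to the identity. The isotopy
is Hamiltonian, since $H^1_{\mathrm{c}}(\R^{2m})=0$. So the two classes
agree.
\end{proof}

\begin{lem}
\label{lem:reglue}
Let $\Sigma$ be divided into two sides by a closed hypersurface
$\Gamma=\Gamma_1\sqcup\Gamma_2$. Suppose that a neighbourhood of $\Gamma$
has an involution $\iota$ that exchanges $\Gamma_1$ and $\Gamma_2$ and
preserves $\omega$, the orientation of the characteristics and the two
sides. Let $\Sigma'$ be obtained by cutting along $\Gamma$ and regluing
with~$\iota$. Then $[\Sigma']=[\Sigma]$.
\end{lem}

\begin{proof}
Choose a complete transversal $\Omega$ that is transverse to $\Gamma$ and
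$\iota$-invariant in a small invariant neighbourhood of~$\Gamma$.
Choose it so dense that every characteristic segment from a point
$x\in\Omega$ to $T(x)$ that meets $\Gamma$ stays in this neighbourhood.
To arrange this, pick the discs near $\Gamma_1$ first, copy them
by~$\iota$, and then add discs away from~$\Gamma$.

Count $\Gamma$ as part of one of the sides. Then $\Sigma'$ and $\Sigma$
are identified as sets, and $\Omega$ is identified piecewise
symplectically with a complete transversal in~$\Sigma'$. The new return
map is given by $T'(x)=T(x)$ if $x$ and $T(x)$ lie on the same side, and
$T'(x)=\iota(T(x))$ otherwise. The points $T(x)$ of the second kind
form an $\iota$-invariant tile. So $T'$ is the composition of $T$ with
a swap.
\end{proof}

\subsection{Boundaries of symplectic manifolds}

\begin{prop}
\label{prop:boundary}
For any compact symplectic manifold $V$ of dimension $2m+2$ we have
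$[\partial V]=0$.
\end{prop}

\begin{proof}
We begin with a round sphere in $\C^{m+1}$. Choose a complete transversal
made of discs that meet each Hopf circle at most once, and order these
discs. The points whose circle meets no earlier disc form a tile, and its
first return map is the identity. So the class of the sphere is zero by
Lemma~\ref{lem:induced}.

For each index $k$ fix a diagonal quadratic form $Q_k$ of index $k$
on~$\R^{2m+2}$, with coefficients~$\pm 1$. Let $H$ be a Morse function on
$V$ with distinct critical values and with $\partial V$ as its regular
top level. After composing $H$ with a diffeomorphism supported near the
critical points, we may assume that $H=\mathrm{const.}+Q_k$ in Darboux
coordinates near each critical point of index~$k$. By
Lemma~\ref{lem:deform}, the class of a regular level, oriented by~$X_H$,
can only change at a critical value. We claim that the jump is an element
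$J_k\in K$ that depends on nothing but the index.

Let $p$ be a critical point with $H(p)=c$. Take a small ball in the
Darboux chart around~$p$, and a bump function $b$ that equals $1$ near
$p$ and is supported in the interior of the ball. For $\delta>0$ small,
the hypersurfaces
\[ \Sigma_{\pm}:=\{H=c\pm\delta b\}\]
are smooth and isotopic to the levels $\{H=c\pm\delta\}$. They coincide
outside the support of~$b$, and they meet the boundary of the ball
transversely. Form $\Sigma'_{\pm}$ in the same way at any other critical
point of index~$k$, possibly on a different manifold, using the same
ball, $b$ and~$\delta$. Exchanging the parts inside the two balls turns
$\Sigma_+\sqcup\Sigma'_-$ into $\Sigma_-\sqcup\Sigma'_+$. By
Lemma~\ref{lem:reglue},
\[ [\Sigma_+]-[\Sigma_-]=[\Sigma'_+]-[\Sigma'_-],\]
which proves the claim.

The jump $J_0$ is the class of a round sphere, so $J_0=0$. Now modify the
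function $|z|^2$ on a ball in $\C^{m+1}$, between two of its levels, by
introducing a cancelling pair of critical points of index $k$
and~$k+1$. The levels below and above this pair are still round spheres.
Hence $J_k+J_{k+1}=0$. So all $J_k$ vanish, and with them
$[\partial V]$.
\end{proof}

Recall that a \emph{symplectic cap} of $(M,\xi)$ is a compact symplectic
manifold whose only boundary is $(M,\xi)$, as a concave boundary. The
symplectic form then restricts on $M$ to the differential of a contact
form for~$\xi$. The following is \cite[Theorem~1.6]{coet20}; it was
obtained independently in~\cite{laza20}.

\begin{thm}[Conway--Etnyre, Lazarev]
Every closed contact manifold has a symplectic cap.
\end{thm}

Any two contact forms for $\xi$ are joined by a linear path of contact
forms. So Lemma~\ref{lem:deform} and Proposition~\ref{prop:boundary} give
\begin{equation}
\label{eqn:vanish}
[(M,\rmd\alpha)]=0
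\end{equation}
for every contact form $\alpha$ on a closed manifold $M$ of
dimension $2m+1$.

\subsection{Open books with long return time}
\label{subsection:openbook}
We use the following theorem~\cite{giro02}; see also~\cite{bhh23}, and
\cite[Section~7.3]{geig08} for the construction of contact open books.

\begin{thm}[Giroux]
Every closed, connected contact manifold is contactomorphic to the
contact open book determined by a Weinstein domain $(W,\lambda)$ and an
exact symplectomorphism $\mu$ of $W$ that is the identity near the
boundary.
\end{thm}

From now on, $W$ is such a page for $(M,\xi)$. It is connected, and
since $\dim W\geq 4$, so is its boundary~$B$. We can therefore write
$\mu^*\lambda=\lambda+\rmd\tau$ with $\tau=0$ near~$B$. Extend $\mu$ by
the identity and $\tau$ by zero to~$\hW$. After a small perturbation of
$B$ in $\hW$ we may assume that $\alpha_B$ is non-degenerate. Let
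$\phi^t$ be its Reeb flow, acting also on the cylindrical end. The set
$\calP\subset\R$ of all $t$ for which $\phi^t$ has a fixed point, together
with~$0$, is then countable. Fix $c>0$ with
\begin{equation}
\label{eqn:c}
kc\notin\calP\;\;\text{for all integers $k\geq 1$}.
\end{equation}

Let $G\co\hW\rightarrow\R$ be a smooth function that vanishes on $W$, is
a convex function of $\rho$ on the end, and equals $c\rho-c'$ for
$\rho\geq 2$. Write $f$ for the composition of $\mu$ with the time-one
map of~$G$. Thus $f=\phi^c$ on $\{\rho\geq 2\}$, and $f$ has no periodic
points there.

For large $L$, the contact form
\[ \alpha_L:=\lambda+(L-G)\,\rmd\varphi \]
on $\R\times\{G<L\}$ is invariant under
$(\varphi,x)\mapsto(\varphi-1-\tau(x)/L,\mu(x))$ and descends to the
quotient. Near $G=L$, introduce polar coordinates $(r,\theta)$ by
$\pi r^2=L-G$ and $\theta=2\pi\varphi$. Then
\[ \alpha_L=\frac{L+c'-\pi r^2}{c}\,\alpha_B+\frac{r^2}{2}\,\rmd\theta,\]
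which extends as a contact form over a binding $B=\{r=0\}$. We obtain a
closed contact manifold $(M_L,\alpha_L)$. This is the usual construction
of a contact open book, for a particular choice of the return time and of
the profile functions near the binding. By Gray stability it is
contactomorphic to $(M,\xi)$.

The Reeb vector field is directed by $\partial_{\varphi}+X_G$, and it is
tangent to the binding. The page $\{\varphi=0\}$ is a copy of
$(\{G<L\},\lambda)$, and its return map is the restriction of~$f$,
whatever the value of~$L$. The return time is $L+\tau$ on $W$ and
$L-G+\rho G'(\rho)\geq L$ on the end. So it becomes uniformly large
with~$L$.

\begin{rem}
Near the binding, the Reeb flow is the composition of $\phi^t$ with a
commuting circle action. Condition~\eqref{eqn:c} makes the two
incommensurable, so that periodic orbits survive only in the fixed point
set of the action. This device is due to Katok~\cite{kato73}; for Reeb
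flows see~\cite[Section~3]{agz18}. Open books with long return time were
used for a different purpose by Sa\u{g}lam~\cite{sagl20}.
\end{rem}

\subsection{Removing the periodic points of the return map}

\begin{prop}
\label{prop:tame}
There is an element $g$ of the group generated by $\Alt$ and $\Ham(\hW)$
such that the periodic points of $g\circ f$ form a thin set.
\end{prop}

\begin{proof}
Split $\hW$ into the $f$-invariant sets $\hW_{\out}:=\{\rho>2\}$ and
$\hW_{\inn}:=\hW\setminus\hW_{\out}$. Write $f=f_{\inn}f_{\out}$, where
each factor equals $f$ on the corresponding set and the identity on the
other. Then $f_{\inn}\in\Pi$.

\emph{Step 1.} We replace $f_{\inn}$ by a map whose periodic points form
a thin set. Fix one large value of~$L$. Choose a complete transversal
$\Omega\subset M_L$ that contains the part $\hW\setminus\{\rho>3\}$ of the
page as a component, and let $T$ be its return map. The invariant
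hypersurface $\{\rho=2\}$ of $M_L$ splits $\Omega$ into $T$-invariant
tiles $\Omega_{\inn}\supset\hW_{\inn}$ and $\Omega_{\out}$. By
Lemma~\ref{lem:induced}, $[T|_{\Omega_{\inn}}]=[f_{\inn}]$.
So~\eqref{eqn:vanish} gives
\[ [f_{\inn}]=[T_*],\;\;\text{where}\;\;
T_*:=(T|_{\Omega_{\out}})^{-1}.\]
By~\eqref{eqn:c}, all periodic points of $T_*$ lie in the binding.
The binding is transverse to~$\Omega$, so they form a thin set.

Choose an open set $O\subset B$ disjoint from $\phi^c(O)$. Embed
$\Omega_{\out}$ piecewise symplectically as a tile
$P\subset(2,\infty)\times O$, and regard $T_*$ as an element of $\Pi$
that is the identity outside~$P$. We then have $P\cap f(P)=\emptyset$
and $T_*f_{\inn}^{-1}\in\calN$, that is, $T_*f_{\out}\in\calN f$.

\emph{Step 2.} We separate $P$ from the remaining dynamics and remove the
fixed points in~$\hW_{\inn}$. Let $\sigma_1$ be the swap of $P$ and $f(P)$
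given by~$f$. Then $\sigma_1f_{\out}$ is the identity on
$\hW_{\inn}\cup P$. On $\hW_{\out}\setminus P$ it is the first return map
of~$f$, so it has no periodic points there.

Let $\sigma_2$ be a swap of $\hW_{\inn}$ with a copy of it in
$\hW_{\out}\setminus P$. The orbits of $\sigma_2\sigma_1f_{\out}$ in
$\hW\setminus P$ are those of $\sigma_1f_{\out}$ in
$\hW_{\out}\setminus P$, with one extra step through $\hW_{\inn}$ before
each visit to that copy. None of them is periodic. Hence
\[ f_1:=T_*\sigma_2\sigma_1f_{\out}\]
equals $T_*$ on $P$ and has no periodic points outside~$P$. It coincides
with $f$ on $\{\rho>\rho_0\}$ for some large~$\rho_0$. Since $\Sym$ is
normal in $\Pi$, we have $f_1\in\calN f$. Write $f_1=g_1kf$ with
$g_1\in\Sym$ and $k\in\Ham(\hW)$.

\emph{Step 3.} We correct the parity. Let $P_1$ be the tile associated
with $g_1$ by Lemma~\ref{lem:parity}. By~\eqref{eqn:c} and the
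countability of $\calP$ there is a real number $b\notin\calP$ with
\[ ic+lb\notin\calP\;\;\text{for all integers $i\geq 1$ and
$l$}.\]
Choose an open set $O_1\subset B$ disjoint from $\phi^b(O_1)$, and a copy
of $P_1$ in $(\rho_0,\infty)\times O_1$. Let $\sigma_3$ be the swap
of this copy with its image under~$\phi^b$.

On $\{\rho\leq\rho_0\}$ and on $W$, the map $\sigma_3f_1$ equals~$f_1$.
On $\{\rho>\rho_0\}$, its $i$th iterate sends a point $x$ to
$\phi^{ic+lb}(x)$ for some $l\in\Z$, so it has no periodic points there.
Thus $g:=\sigma_3g_1k$ is as desired, since $\sigma_3g_1\in\Alt$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
(a) Let $g$ be as in Proposition~\ref{prop:tame}. The map $f\circ g$ is
conjugate to $g\circ f$ by the diffeomorphism~$f$, so its periodic points
also form a thin set~$E$. By Theorem~\ref{thm:plugs}(b) there is a plug
over $\hW$ with holonomy $g$ outside a thin set~$E'$. Stack it on top of
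a plug from Theorem~\ref{thm:plugs}(a) that traps $E\cup E'$. In the
combined plug, every point $x\in\hW$ is either trapped, or else
$x\notin E$ and the holonomy sends $x$ to~$g(x)$.

This plug has support in $(0,\ell)\times U$ for some $\ell>0$ and some
relatively compact open set $U\subset\hW$. Neither $\ell$ nor $U$ depends
on~$L$. Now choose $L$ so large that the closure of $U$ lies in the page of
$M_L$ and the return time exceeds~$\ell$. Insert the plug into the flow
box $(0,\ell)\times U$ that starts at the page. The result is an almost
transverse Liouville graph $\Sigma_1$ over~$M_L$.

Consider a closed characteristic of $\Sigma_1$ outside the binding. It
cannot be contained in the plug, so it meets the page. Its successive
intersection points with the page are not trapped. They therefore form a
periodic orbit of $f\circ g$ outside~$E$, which is impossible. So all
closed characteristics of $\Sigma_1$ lie in the binding.

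Choose finitely many disjoint, small, open transverse discs near the
binding, and compact subsets of their intersections with the binding that
together meet every Reeb orbit in~$B$. These subsets are thin.
For $\delta$ small, the flow boxes of length $\delta$ over the discs are
disjoint from each other and from the first plug. Insert plugs from
Theorem~\ref{thm:plugs}(a) that trap these subsets. Since their holonomy
is the identity, a closed characteristic of the resulting Liouville graph
$\Sigma$ would come from a closed characteristic of $\Sigma_1$ that
misses the trapped sets. There is none. The contactomorphism from $M_L$
to $(M,\xi)$ lifts to the symplectisations, and (a) is proved.

(b) Fix a contact form $\alpha$ for~$\xi$, and use $a=\log s$ as the
coordinate on the symplectisation. Let $\Phi\co\R\times M\rightarrow\R$
be a smooth function with regular zero level~$\Sigma$, positive above and
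negative below~$\Sigma$, and equal to $\pm1$ outside a compact set.
With $\gamma$ the standard Gaussian density, set
\[ \Phi_{\nu}(a,x):=\int_{\R}\Phi(a+\nu y,x)\,\gamma(y)\,\rmd y,
\;\;\;\nu\in[0,1].\]
This family is smooth, and $\Phi_0=\Phi$.

Suppose that $\nu>0$ and $\Phi_{\nu}(a,x)=0$. Since $\Sigma$ is a graph,
the function $y\mapsto\Phi(a+\nu y,x)$ has a single zero~$y_0$, and it has
the sign of $y-y_0$. Integration by parts and the vanishing of
$\Phi_{\nu}(a,x)$ give
\[ \partial_a\Phi_{\nu}(a,x)=\frac{1}{\nu}\int_{\R}
(y-y_0)\,\Phi(a+\nu y,x)\,\gamma(y)\,\rmd y>0.\]
Moreover, $\Phi_{\nu}\rightarrow\pm 1$ uniformly as
$a\rightarrow\pm\infty$. So the zero levels $\Sigma^{\nu}$ of $\Phi_{\nu}$
form a smooth isotopy with $\Sigma^0=\Sigma$, and for $\nu>0$ they are
graphs of smooth functions.

Parametrise this isotopy by embeddings
$j_{\nu}\co M\rightarrow\R^+\times M$, with $j_1$ a section, and set
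$\beta_{\nu}:=j_{\nu}^*(s\alpha)$. For $\nu>0$, the composition of
$j_{\nu}$ with the projection to $M$ is a diffeomorphism isotopic to the
identity that carries $\ker\beta_{\nu}$ to~$\xi$. This gives~(i), and the
inequality in (ii) follows by continuity. The remaining statements hold
because $\Sigma$ is an almost transverse Liouville graph without closed
characteristics. This completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{Calculations for the model plug}
\label{appendix}
We verify statements (i) and (ii) in the proof of
Proposition~\ref{prop:model}.

\begin{proof}[Proof of (i)]
Since $Zu=u$, a flow line of $Z$ either lies in the cone $\{u=0\}$ or
misses it. In the first case $e$ vanishes along it. In the second case
$e$ is smooth near it, and differentiating~\eqref{eqn:cubic} gives
\[ (3e^2+t^2+\psi^2)\,Ze=u-2e\psi\,Z\psi.\]
We have $|u|=|e|\,(e^2+t^2+\psi^2)$ and $|2e\psi|\leq e^2+\psi^2$. Hence
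\[ |Ze|\leq|e|+|Z\psi|,\]
which is bounded on the support of~$\kappa$.
\end{proof}

\begin{proof}[Proof of (ii)]
On $N$ we have $\psi=0$, so $e$ is a function $e(t,u)$. It satisfies
\[ e(t,-u)=-e(t,u)\;\;\;\text{and}\;\;\;
e(\nu t,\nu^3u)=\nu\,e(t,u)\;\;\text{for $\nu>0$}.\]
It follows that $\int_{\R}e^2\,\rmd t=c_0|u|$ on $N$, with
$c_0:=\int_{\R}e(t,1)^2\,\rmd t$. This constant is positive and finite,
since $0<e(t,1)\leq\min(1,t^{-2})$.

It remains to see that
\[ q:=\int_{\R}(1-\kappa^2)\,e^2\,\rmd t\]
is a smooth function on~$\C^m$. The integrand is smooth, because
$\kappa=1$ near~$\Delta$. For $|t|\geq 1$ we have $|e|\leq|u|/t^2$. By
repeated differentiation of~\eqref{eqn:cubic}, each $w$-derivative of $e$
is the quotient by $3e^2+t^2+\psi^2$ of a polynomial in lower derivatives
of $e$ and in derivatives of $u$ and~$\psi$. By induction, all these
derivatives of $e$ are $O(t^{-2})$, locally uniformly in~$w$. So we may
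differentiate under the integral sign.
\end{proof}

\end{document}
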